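\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\dd}{{\mathrm d}}
\newcommand{\pa}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\Ga}{\Gamma}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fe}{{\mathfrak e}}
\newcommand{\inn}[1]{\langle#1\rangle}
\renewcommand{\phi}{\varphi}
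\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Harm}{Harm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Obstructions to Jacobi fields along harmonic 2-spheres]{Jacobi fields along harmonic 2-spheres are obstructed by a holomorphic function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lemaire and Wood found harmonic 2-spheres in $S^3$ and $S^4$ with non-integrable Jacobi fields. The obstructions to integrability are contained in the reduced energy. We show that, for any harmonic 2-sphere in any compact symmetric space, this is the real part of a holomorphic function in suitable coordinates. For a round sphere of any dimension, the function is an explicit cubic. It follows that non-integrability always produces slowly converging singularities and heat flows. For spheres we find the optimal {\L}ojasiewicz inequality and the exact slow rate; for Grassmannians we show that there is no uniform rate.
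\end{abstract}

\subjclass[2020]{Primary 58E20, Secondary 53C43}
\keywords{harmonic map; Jacobi field; normal form; tangent map.}

\maketitle

\section*{Introduction}

Let $\phi$ be a \emph{harmonic map}, i.e., a critical point of the energy $E$. The solutions of the linearized equation at $\phi$ are its \emph{Jacobi fields}, and such a field is \emph{integrable} when it is the initial velocity of a family of harmonic maps. For real-analytic manifolds, all obstructions to integrability are contained in one analytic function $f$ on the space of Jacobi fields, the \emph{reduced energy}. Its critical points correspond to the harmonic maps near $\phi$, and it vanishes identically precisely when every Jacobi field is integrable.

This function also controls the approach of a singular harmonic map to its tangent map \cite{Si1}. If $f\equiv0$, the convergence is like a power of the distance to the singularity. If the leading term of $f$ is positive somewhere, there are solutions which converge only logarithmically \cite{AdSi}; see also \cite{GuWh,ChHu}. For such questions one needs the function $f$, and not only its critical set.

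We consider maps from $S^2$. All Jacobi fields are integrable when the codomain is $S^2$ \cite{GuWh} or $\CC P^2$ \cite{LeWo1}. L.~Lemaire and J.~C.~Wood \cite{LeWo} showed that this fails for $S^3$ and $S^4$, at the non-full maps having extra eigenfunctions in the sense of \cite{MoRo,EjKo,Ko}. Since then, L.~Fern\'andez \cite{Fe} has found the dimension of the space of harmonic $2$-spheres in $S^{2m}$, and M.~Karpukhin \cite{Ka} has extended the twistor lifting of Jacobi fields to that case. G.~Ball and J.~Madnick \cite{BaMa} have bounded the index and nullity of full maps. For symmetric spaces of compact type, Q.~Chen, S.~Huang and X.~Xu \cite{CHX} have computed the index plus half the nullity. These works concern the critical set and the second variation.

Here we study the energy to all orders. We show that, \emph{for any harmonic map from $S^2$ to any compact symmetric space, there are real-analytic coordinates in which $f$ is the real part of a holomorphic function} (Theorem \ref{th:hol}). For spheres we determine that function. \emph{If $\phi:S^2\to S^n$ is full in a subsphere of codimension $k$ and has $r$ pairs of extra eigenfunctions, then, in suitable coordinates and with no remainder,
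$$
f=\Re\tr(B^TSB),
$$
where $S$ is a complex symmetric $r\times r$ matrix and $B$ is a complex $r\times k$ matrix} (Theorem \ref{th:cubic}). The maps of Lemaire and Wood are the cases $k=1,2$ with image in a $2$-sphere.

There are three consequences for the analysis. First, \emph{a harmonic $2$-sphere in a compact symmetric space has a non-integrable Jacobi field if and only if it is the tangent map of a harmonic map on a punctured $3$-ball which converges to it only logarithmically} (Theorem \ref{th:slow}). Second, \emph{near any harmonic $2$-sphere in $S^n$ we have $|E(u)-E(\phi)|\le C\|\tau(u)\|_{L^2}^{3/2}$, and the exponent is optimal whenever there is a non-integrable Jacobi field} (Corollary \ref{cor:Loj}); \emph{the only possible slow rate is then $1/\lvert\ln|x|\rvert$} (Theorem \ref{th:rate}). Third, \emph{no exponent greater than one, and no power of the logarithm, works for all complex Grassmannians} (Theorem \ref{th:Gr}). Each rate has a counterpart for the heat flow. All these results are local in the $C^{2,\al}$ topology; we do not consider bubbling.

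Our method is to complexify the equation and split its solutions into two halves by factorizing Uhlenbeck's extended solutions \cite{Uh}. This idea comes from the d'Alembert formula of I.~Krichever \cite{Kr}, cf.\ \cite{DPW}. To first order it gives a complex structure on Jacobi fields, which should be compared with the conjugate fields of \cite{MoRo,EjKo,CHX}. The new point is that the obstructions split as well, and that this forces the energy itself to split.

In \S\ref{sec:prelim} we recall the reduced energy and extended solutions. The general normal form is proved in \S\ref{sec:main} and made explicit for spheres in \S\ref{sec:spheres}. Rates of convergence are discussed in \S\ref{sec:rates}, and the examples in Grassmannians are given in \S\ref{sec:Gr}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The reduced energy}\label{sub:red}

Let $\phi:S^2\to N$ be a harmonic map to a compact real-analytic Riemannian manifold. Let $J$ be its Jacobi operator, $K=\ker J$, and $\Pi$ the $L^2$-projection onto $K$. We write $\tau$ for the tension field and $\|\cdot\|$ for the $L^2$ norm. For a small $C^{2,\al}$ section $w$ of $\phi^{-1}TN$, put $\Ee(w)=E(\exp_\phi w)-E(\phi)$. The gradient of $\Ee$ is $\Mm(w)=-(\dd\exp_\phi)_w^*\,\tau(\exp_\phi w)$, with linearization $J$.

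We recall the Lyapunov--Schmidt reduction, see \cite[Chapter 3]{Si2}. There is a unique analytic germ $\Psi(v)=v+O(|v|^2)$ \ $(v\in K)$ with $\Pi\Psi(v)=v$ and $\Mm(\Psi(v))\in K$. The \emph{reduced energy} $f=\Ee\circ\Psi$ satisfies
\begin{equation}\label{grad}
\nabla f=\Mm\circ\Psi,\qquad f(v)=O(|v|^3).
\end{equation}
The map $v\mapsto\exp_\phi\Psi(v)$ identifies its critical points with the harmonic maps near $\phi$. All Jacobi fields are integrable if and only if $f\equiv0$ \cite[Lemma 1]{AdSi}. For small $w$ and $v=\Pi w$, we have the elliptic estimate $\|w-\Psi(v)\|_{W^{2,2}}\le C\|\Mm(w)\|$, and hence
\begin{equation}\label{est}
\begin{aligned}
|\Ee(w)-f(v)|&\le C\|\Mm(w)\|^2,\\
|\nabla f(v)-\Pi\Mm(w)|&\le C\|w\|_{C^{2,\al}}\|\Mm(w)\|.
\end{aligned}
\end{equation}

Suppose that $\phi$ is fixed by a compact group $\Ga$ acting isometrically on $S^2$ and $N$. Then $\Psi$ is equivariant, and the restriction of $f$ to the fixed space $K^\Ga$ is the reduced energy for $\Ga$-invariant maps.

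A Killing field $Y$ of $N$ induces a vector field $\tilde Y$ on the space of sections $w$ which annihilates $\Ee$. By \eqref{grad}, \emph{$\Pi\tilde Y\circ\Psi$ is an analytic vector field on $K$ which annihilates $f$ and has the value $Y\circ\phi$ at $0$.}

\subsection{Symmetric spaces and extended solutions}

From now on $N$ is a compact symmetric space. Fix $z_0\in S^2$ and put $o=\phi(z_0)$. Let $G\subset\mathrm U(\ell)$ be the isometry group of $N$, $s_x$ the symmetry at $x$, and $s=s_o$. Let $\fp\cong T_oN$ be the $(-1)$-eigenspace of $\operatorname{Ad}s$ in the Lie algebra $\fg$. The Cartan map $x\mapsto s_xs$ covers a component of the fixed set of the involution $\iota(g)=sg^{-1}s$. It is a totally geodesic isometric immersion for a suitable bi-invariant metric on $G$. We may therefore regard maps near $\phi$ as $\iota$-invariant maps to $G$, with $\phi(z_0)=1$. Identifying $y\in\fp$ with the Killing field $y\phi+\phi y$ along $\phi$, we have
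$$
K=\fp\oplus K_*,\qquad K_*=\{v\in K:v(z_0)=0\}.
$$

A superscript $c$ denotes complexification, and inner products are extended complex-bilinearly. For $u:S^2\to G^c$ and $\la\in\CC\setminus\{0\}$, put
$$
\al^u=(1-\la^{-1})A'+(1-\la)A'',\qquad A'=\tfrac12u^{-1}\pa u,\quad A''=\tfrac12u^{-1}\pb u.
$$
By the Maurer--Cartan equation, the curvature of $\dd+\al^u$ is
\begin{equation}\label{curv}
\tfrac12(\la-\la^{-1})\,\dd(A'-A'')=c\,(\la-\la^{-1})\,u^{-1}\tau(u)\,\mathrm{vol},
\end{equation}
where $c$ is a non-zero constant. Call $u$ \emph{based} if $u(z_0)=1$. As $S^2$ is simply connected, a based harmonic map has a unique \emph{extended solution} $\Phi_u$ with $\Phi_u^{-1}\dd\Phi_u=\al^u$ and $\Phi_u(z_0)=1$ \cite{Uh}. It is holomorphic in $\la$, and it equals $1$ at $\la=1$ and $u$ at $\la=-1$. Write $\Phi=\Phi_\phi$. Differentiation shows that
\begin{equation}\label{iota}
\Phi_{\iota u}(\la)=s\,\Phi_u(-\la)\,u^{-1}s.
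\end{equation}

Extended solutions lie in the Banach algebra $\Aa$ of absolutely convergent series $\sum_{j\in\mathbb Z}a_j\la^j$ \ $(|\la|=1)$ with $a_j\in C^{2,\al}(S^2,\End\CC^\ell)$. Let $\Aa_+$ and $\Aa_-$ be the subalgebras of series involving only $j\ge0$ and only $j\le0$, respectively.

\subsection{Deformations of finite order}

Throughout, $R$ denotes a finite-dimensional commutative local $\CC$-algebra, such as $\CC[\ep]/(\ep^2)$. Its maximal ideal $\fm_R$ is nilpotent, so analytic operations extend to coefficients in $R$ by finite Taylor expansion.

An \emph{$R$-deformation} of $\phi$ is an expression $u=\exp_\phi w$, where $w$ is a smooth section of $\phi^{-1}T^cN\otimes\fm_R$. Equivalently, $u=\phi\exp X$ with $X:S^2\to\fg^c\otimes\fm_R$ and $\iota u=u$. Let $\Harm(R)$ be the set of those with $\tau(u)=0$. They take values in a Lie group with Lie algebra $\fg^c\otimes R$, so the based ones have extended solutions.

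Let $F$ be the holomorphic extension of $f$ to a neighbourhood of $0$ in $K^c$. Solving the equation $(1-\Pi)\Mm(w)=0$ modulo successive powers of $\fm_R$, we see that $v\mapsto u=\exp_\phi\Psi(v)$ is a bijection
\begin{equation}\label{points}
\{v\in K^c\otimes\fm_R:\dd F(v)=0\}\longrightarrow\Harm(R).
\end{equation}
Under it, $F(v)=E(u)-E(\phi)$.

We shall use Krull's intersection theorem in the following form. Let $\Oo$ be a ring of convergent power series with maximal ideal $\fm$. \emph{An element of $\Oo$ which vanishes at all zeros of an ideal $I$, with coordinates in any $\fm_R$, belongs to $I$.} To see this, take $R=\Oo/(I+\fm^j)$ for each $j$.

\section{Main result}\label{sec:main}

\subsection{The holomorphic normal form}

\begin{thm}\label{th:hol}
Let $\phi:S^2\to N$ be a harmonic map to a compact symmetric space. Then there are a complex structure on $K_*$, a germ of a holomorphic function $W$ on $K_*$, and a germ of a real-analytic diffeomorphism $h$ of $K=\fp\oplus K_*$, with $W(0)=0$, $h(0)=0$ and $\dd h_0=\mathrm{Id}$, such that
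$$
f\bigl(h(y,\zeta)\bigr)=\Re W(\zeta)\qquad(y\in\fp,\ \zeta\in K_*).
$$

Suppose that $\phi$ is fixed by a compact group $\Ga$ which acts by rotations of $S^2$ fixing $z_0$ and by isometries of $N$. Then the complex structure and $W$ can be chosen $\Ga$-invariant, and $h$ equivariant.
\end{thm}

The proof, given in \S\ref{sub:proof}, rests on three lemmas.

\subsection{Splitting of harmonic deformations}

For based $u,u'\in\Harm(R)$, write $u\sim_\pm u'$ if $\Phi_u^{-1}\Phi_{u'}\in\Aa_\pm\otimes R$. Since $\Phi_u^{-1}\Phi_{u'}\equiv1$ modulo $\fm_R$, these are equivalence relations. Complex conjugation $u\mapsto(u^*)^{-1}$ conjugates $\Phi_u$ on $|\la|=1$, and so interchanges them.

\begin{lem}\label{lem:split}
{\rm(i)} Given based $u_1,u_2\in\Harm(R)$, there is a unique based $u_1*u_2\in\Harm(R)$ with $u_1\sim_+u_1*u_2\sim_-u_2$.

{\rm(ii)} There is a $\Ga$-equivariant holomorphic map $\rho$, from a neighbourhood of $\phi$ in $C^{2,\al}(S^2,\End\CC^\ell)$ to that space, such that $\rho(u)=u*\phi$ for every $R$ and every based $u\in\Harm(R)$.
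\end{lem}

\begin{proof}
(i) We first ignore the condition $\iota u=u$. A $\fg^c$-valued element of $\Aa$ which vanishes at $\la=1$ has the form $\sum_{j\ne0}a_j(\la^j-1)$. It is thus uniquely a sum of such elements of $\Aa_+$ and $\Aa_-$. By induction on the powers of $\fm_R$, we obtain a unique factorization
$$
\Phi_{u_1}^{-1}\Phi_{u_2}=g_+g_-^{-1},\qquad g_\pm=\exp X_\pm,
$$
where $X_\pm\in\Aa_\pm\otimes\fm_R$ are $\fg^c$-valued and vanish at $\la=1$.

Put $\tilde\Phi=\Phi_{u_1}g_+=\Phi_{u_2}g_-$. Comparing the two expressions, we see that $\tilde\Phi^{-1}\pa\tilde\Phi$ involves only $\la^{-1}$ and $\la^0$, and $\tilde\Phi^{-1}\pb\tilde\Phi$ only $\la^0$ and $\la^1$. Both vanish at $\la=1$. Hence $\tilde\Phi^{-1}\dd\tilde\Phi=\al^u$ with $u=\tilde\Phi(-1)$. By \eqref{curv}, $u$ is harmonic; it is based, and $\Phi_u=\tilde\Phi$. It is unique, because an element of $\Aa_+\cap\Aa_-$ is independent of $\la$.

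By \eqref{iota}, $\iota$ preserves both relations, so uniqueness gives $\iota u=u$.

(ii) On $S^2$, the operator $\pb$ is an isomorphism from the $C^{2,\al}$ functions vanishing at $z_0$ to the $C^{1,\al}$ forms of type $(0,1)$. So, for any $u$ near $\phi$, harmonic or not, the linear problem
$$
\pb g=g\,\Phi\,(\al^u-\al^\phi)^{0,1}\,\Phi^{-1},\qquad g(z_0)=1
$$
has a unique solution $g\in\Aa$, which depends holomorphically on $u$. By the inverse function theorem, $(g\Phi)^{-1}\Phi=g_+g_-^{-1}$ for unique $g_\pm\in\Aa_\pm$ which are close to $1$ and equal to $1$ at $\la=1$; these are holomorphic in $u$. Put $\rho(u)=\phi\,g_-(-1)$. Both steps are equivariant, and have unique solutions over $R$ also. For based $u\in\Harm(R)$ we have $g\Phi=\Phi_u$, so that $\rho(u)=u*\phi$.
\end{proof}

Take $R=\CC[\ep]/(\ep^2)$, so that $\Harm(R)=K^c$. The lemma gives $K_*^c=K'\oplus K''$, where
$$
K'=\{v\in K_*^c:\phi+\ep v\sim_-\phi\},\qquad K''=\{v\in K_*^c:\phi+\ep v\sim_+\phi\}.
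$$
Since $K''=\overline{K'}$, projection onto $K'$ gives $K_*$ a complex structure. On $K_*^c$, this projection is $\dd\rho_\phi$.

\subsection{The energy and the obstructions}

The next lemma is a finite-order version of the quantization of energy, cf.\ \cite{Va}.

\begin{lem}\label{lem:energy}
$E(u)=E(\phi)$ for all $u\in\Harm(R)$.
\end{lem}

\begin{proof}
After a translation, we may assume that $u$ is based. Write $\la=e^{it}$, $\al=\al^u$ and $\Theta=\Phi_u^{-1}\pa_t\Phi_u$, so that $\dd\Theta+[\al,\Theta]=\pa_t\al$. Flatness and Stokes' theorem give
$$
-\tfrac12\int_{S^2}\inn{\Theta,[\al\wedge\al]}=\int_{S^2}\inn{\pa_t\al\wedge\al}=i(\la+\la^{-1}-2)\int_{S^2}\inn{A'\wedge A''}.
$$
On integrating in $t$, we find that $E(u)$ is a fixed multiple of the integral over $S^1\times S^2$ of the pull-back by $\Phi_u$ of the Cartan $3$-form. This $R$-valued form is closed. Writing $\Phi_u=\Phi\exp X$, we have a homotopy $\Phi\exp(aX)$ \ $(0\le a\le1)$ from $\Phi$ to $\Phi_u$, and the result follows.
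\end{proof}

We now show that the obstruction to extending a deformation in one half is orthogonal to the Jacobi fields of the other half.

\begin{lem}\label{lem:obs}
Let $\fe\subset\fm_R$ be an ideal with $\fm_R\fe=0$. Let $u$ be an $R$-deformation which, modulo $\fe$, is harmonic and based and satisfies $u\sim_-\phi$. Then $\tau(u)$, which is a section of $\phi^{-1}T^cN\otimes\fe$, satisfies
$$
\int_{S^2}\inn{\tau(u),v}=0\qquad\text{for all }v\in\fp^c\oplus K''.
$$
\end{lem}

\begin{proof}
For $v\in\fp^c$, this follows from the invariance of $E$ under isometries.

Call a $1$-form depending on $\la$ \emph{admissible} if its $(1,0)$-part involves only powers $\la^j$ with $j\le0$, and its $(0,1)$-part only those with $j\le1$. Let $\nabla=\dd+[\al^\phi,\cdot\,]$. For $v\in K''$, write $\Phi_{\phi+\ep v}=\Phi(1+\ep\xi)$. Then $\xi\in\Aa_+$, $\xi(1)=0$ and $\xi(-1)=\phi^{-1}v$. The form $\nabla\xi$ is the coefficient of $\ep$ in $\al^{\phi+\ep v}$, so it is admissible.

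Modulo $\fe$ we have $\Phi_u=\Phi\exp X$, where $X$ is $\fg^c$-valued and involves no positive powers of $\la$. Lift $X$ to such an element of $\Aa_-\otimes\fm_R$, and put $g=\exp X$. Then
$$
\beta=\al^u-(g^{-1}\al^\phi g+g^{-1}\dd g)
$$
is admissible and has coefficients in $\fe$. The connection form in brackets is flat, and equals $\al^\phi$ modulo $\fm_R$. Hence the curvature of $\al^u$ is $\dd^\nabla\beta$.

Put $\nu(\la)=\int\inn{\xi(\la),\phi^{-1}\tau(u)}=\sum_{j\ge0}\nu_j\la^j$. By \eqref{curv},
$$
c\,(\la-\la^{-1})\,\nu(\la)=\int_{S^2}\inn{\xi,\dd^\nabla\beta}=-\int_{S^2}\inn{\nabla\xi\wedge\beta}.
$$
The right-hand side contains no power of $\la$ above the first, so $\nu_j=\nu_{j+2}$ for $j\ge1$. As $\nu_j\to0$, the function $\nu$ is constant. Thus $\nu(-1)=\nu(1)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:hol}}\label{sub:proof}

(a) \emph{Coordinates.} For small $v\in K^c$, put $u=\exp_\phi\Psi(v)$. Define $y=y(v)\in\fp^c$ by $u(z_0)=e^{2y}$, so that $u_*=e^{-y}ue^{-y}$ is based. Let $\zeta(v)$ be the Hermitian $L^2$-projection of the matrix-valued function $\rho(u_*)-\phi$ onto $K'$, and put $\eta(v)=\overline{\zeta(\bar v)}\in K''$.

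The differential of $(y,\zeta,\eta)$ at $0$ is the decomposition $K^c=\fp^c\oplus K'\oplus K''$. So these are equivariant holomorphic coordinates, in which $K$ is given by $y=\bar y$, $\eta=\bar\zeta$. Let $I\subset\Oo=\CC\{y,\zeta,\eta\}$ be the ideal generated by the first derivatives of $F$. Let $I'\subset\CC\{\zeta\}$ and $I''\subset\CC\{\eta\}$ be the ideals obtained from it by setting the other variables equal to zero. Denote the maximal ideals of the three rings by $\fm$, $\fm'$, $\fm''$. Note that $I\subset\fm^2$.

\smallskip
(b) \emph{We have}
\begin{equation}\label{ideal}
I=\Oo I'+\Oo I''\quad\text{and}\quad F\in I.
\end{equation}
Indeed, on $\Harm(R)$ the coordinate $\zeta$ depends only on the $\sim_+$ class of $u_*$, and $\eta$ only on its $\sim_-$ class. So, for $u_1,u_2\in\Harm(R)$ and any $y\in\fp^c\otimes\fm_R$, the harmonic deformation $e^y(u_{1*}*u_{2*})e^y$ has coordinates $(y,\zeta(u_1),\eta(u_2))$. By \eqref{points}, a point $(y,\zeta,\eta)$ is therefore a zero of $I$ if and only if $(0,\zeta,0)$ and $(0,0,\eta)$ are. Krull's theorem gives the first assertion. In the same way, Lemma \ref{lem:energy} gives the second.

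\smallskip
(c) \emph{We have}
\begin{equation}\label{mixed}
\begin{aligned}
\pa_yF(0,\zeta,0),\ \pa_\eta F(0,\zeta,0)&\in\fm'I',\\
\pa_yF(0,0,\eta),\ \pa_\zeta F(0,0,\eta)&\in\fm''I''.
\end{aligned}
\end{equation}
To see this, take $R=\CC\{\zeta\}/(\fm'I'+(\fm')^j)$. Let $\fe$ be the image of $I'$, and let $u$ be the $R$-deformation with coordinates $(0,\zeta,0)$. Modulo $\fe$, it is harmonic and based, and has the same coordinates as $u*\phi$; hence $u=u*\phi\sim_-\phi$ modulo $\fe$. Now $\pa_\eta F=-\int\inn{\tau(u),\pa_\eta u}$, and $\pa_\eta u$ lies in $K''$ modulo $\fm_R$. By Lemma \ref{lem:obs}, $\pa_\eta F(0,\zeta,0)$ vanishes in $R$, and similarly so does $\pa_yF(0,\zeta,0)$. Since $j$ is arbitrary, the first line of \eqref{mixed} follows. The second is its conjugate.

\smallskip
(d) \emph{The function $D=F-F(0,\zeta,0)-F(0,0,\eta)$ lies in $\fm^2I$, and its first derivatives lie in $\fm I$.} Choose minimal sets of generators $a_i(\zeta)$ of $I'$ and $b_j(\eta)$ of $I''$. By \eqref{ideal}, any $g\in I$ can be written $\sum c_ia_i+\sum d_jb_j$. Then
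\begin{multline}\label{diff}
g-g(0,\zeta,0)-g(0,0,\eta)\\
=\sum\bigl(c_i-c_i(0,\zeta,0)\bigr)a_i+\sum\bigl(d_j-d_j(0,0,\eta)\bigr)b_j\in\fm I.
\end{multline}
Applying this to the derivatives of $F$ and using \eqref{mixed}, we see that the derivatives of $D$ lie in $\fm I$.

Now take $g=F$. Since $b_j\in\fm^2$, we have $\pa_\eta F(0,\zeta,0)=\sum\pa_\eta c_i(0,\zeta,0)\,a_i$. The $a_i$ are linearly independent modulo $\fm'I'$, so \eqref{mixed} gives $\pa_\eta c_i(0)=0$. Likewise $\pa_yc_i$, $\pa_yd_j$ and $\pa_\zeta d_j$ vanish at $0$. The coefficients in \eqref{diff} therefore lie in $\fm^2$, and $D\in\fm^2I$.

\smallskip
(e) \emph{Removal of $D$.} We use the homotopy method of Moser and Tougeron. On $K$, the function $D$ is real and $f-D=\Re W(\zeta)$, where $W(\zeta)=2F(0,\zeta,0)$. Taking real parts in (d) and averaging over $\Ga$, we can write
$$
D=\inn{b,\nabla f},\qquad\nabla D=M\,\nabla f,
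$$
with $b=O(|v|^2)$ and $M=O(|v|)$ real-analytic and equivariant. Put $f_t=f-tD$ and $X_t=(1-tM^T)^{-1}b$ for $0\le t\le1$. Then $\dd f_t(X_t)=D$, so the flow $h_t$ of $X_t$ satisfies $f_t\circ h_t=f$. As $X_t=O(|v|^2)$, the map $h_1$ is defined near $0$ and is tangent to the identity. Take $h$ to be the inverse of $(y,\zeta)\circ h_1$. \qed

\section{The case of spheres}\label{sec:spheres}

\subsection{Products of eigenfunctions}

Let $\phi:S^2\to S^n$ be a non-constant harmonic map. In this section $\pa=\pa/\pa z$ for a local complex coordinate $z$. By E.~Calabi \cite{Ca}, $\phi$ is full in a subsphere $S^{2m}\subset\RR^{2m+1}$, and it is \emph{isotropic}: $\inn{\pa^i\phi,\pa^j\phi}=0$ for $i+j\ge1$.

Put $k=n-2m$ and $L=\Delta-|\dd\phi|^2$, where $\Delta\ge0$. Let $V$ be the kernel of $L$ on real functions, $V_0$ the span of the components of $\phi$, and $V_*=\{u\in V:u(z_0)=0\}$. Elements of $V\setminus V_0$ are called \emph{extra eigenfunctions}. For a vector field $w$ along $\phi$ we have
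\begin{equation}\label{LJ}
Lw=Jw+2\inn{\dd\phi,\dd w}\phi.
\end{equation}
Hence $K=T\oplus(V\otimes\RR^k)$ and $K_*=T_*\oplus(V_*\otimes\RR^k)$, where $T$ consists of the Jacobi fields tangent to $S^{2m}$ and $T_*=T\cap K_*$.

If $k\ge1$, an $\mathrm O(k)$-invariant complex structure on $K_*$ comes from complex structures on $T_*$ and $V_*$, by Schur's lemma. Since $V$ does not depend on $k$, Theorem \ref{th:hol} recovers the known fact that $\dim V/V_0$ is even (cf.\ \cite{EjKo,Ko}). We denote this dimension by $2r$.

Expanding the energy, we find that the cubic term of $f$ is
\begin{equation}\label{f3}
f_3(v)=-\int_{S^2}\inn{\dd\phi,\dd v}\,|v|^2.
\end{equation}
We therefore consider the symmetric forms
$$
q_x(u,u')=\int_{S^2}\inn{\dd\phi,\dd x}\,uu'\qquad(x\in T,\ u,u'\in V).
$$
By \eqref{LJ} and the symmetry of $L$, they descend to $V/V_0$. They vanish when $x$ is a Killing field.

Let $U:S^2\to V^*$ be the evaluation map. \emph{At each point, the vectors $\pa^jU$ and $\pb^jU$ $(j\ge0)$ span $V^{*c}$.} Indeed, $Lu=0$ reads $\pa\pb u=-|\pa\phi|^2u$. So a solution whose unmixed derivatives all vanish at a point vanishes there to infinite order, and is zero by analyticity.

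We regard elements of $\Sym^2V$ as bilinear forms on $V^*$. The following is an adaptation of Calabi's proof of isotropy.

\begin{lem}\label{lem:iso}
Let $\si\in\Sym^2V$ and $\psi:S^2\to\RR^{2m+1}$. Suppose that $L\psi$ is everywhere a multiple of $\phi$, and that $2\inn{\phi,\psi}+\si(U,U)=0$. Then, for all $i,j\ge0$,
$$
\eta_{ij}:=\inn{\pa^i\phi,\pa^j\psi}+\inn{\pa^i\psi,\pa^j\phi}+\si(\pa^iU,\pa^jU)=0.
$$
\end{lem}

\begin{proof}
We have $\eta_{00}=0$ and $2\eta_{01}=\pa\eta_{00}=0$. Let $a\ge2$, and assume the result for $i+j<a$. If $i+j=a$, then $\eta_{ij}\dd z^a$ is globally defined. If also $i,j\ge1$, the equations for $\phi$, $\psi$ and $U$ express $\pb\eta_{ij}$ through earlier $\eta$'s and products $\inn{\pa^{i'}\phi,\pa^{j'}\phi}$ with $i'+j'\ge1$. So $\eta_{ij}\dd z^a$ is a holomorphic differential on $S^2$, and is zero. Finally, $\eta_{0a}=\pa\eta_{0,a-1}-\eta_{1,a-1}=0$.
\end{proof}

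Part (i) of the next lemma is essentially known, cf.\ \cite{Ba,Be,Ka}.

\begin{lem}\label{lem:prod}
{\rm(i)} Multiplication $\Sym^2V\to C^\infty(S^2)$ is injective.

{\rm(ii)} The space $\{q_x:x\in T_*\}$ has real dimension at least $r(r+1)$.
\end{lem}

\begin{proof}
(i) If $\si(U,U)=0$, apply Lemma \ref{lem:iso} with $\psi=0$. Then $\si(U,\cdot)$ kills every $\pa^jU$ and $\pb^jU$, so it is zero. The values of $U$ span $V^*$, so $\si=0$.

(ii) Since $\dim\Sym^2(V/V_0)=r(2r+1)$, it suffices to show that the annihilator of the $q_x$ in this space has dimension at most $r^2$. Let $\si\in\Sym^2V$ represent an element of the annihilator, and put $b=\si(U,U)$. By \eqref{LJ},
$$
\int\inn{L(b\phi),x}=2\int b\,\inn{\dd\phi,\dd x}=0\qquad(x\in T).
$$
So there is a field $w$ tangent to $S^{2m}$ such that $Jw$ is the tangential part of $\frac12L(b\phi)$. Then $\psi=w-\frac12b\phi$ satisfies the hypotheses of Lemma \ref{lem:iso}.

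Fix a point of $S^2$. Let $Y\subset(V/V_0)^{*c}$ consist of the values there of $DU$, where $D$ is a polynomial in $\pa$ such that $D\phi$ vanishes at that point. By Lemma \ref{lem:iso}, $\si$ is zero on $Y\times Y$.

Any element of $V^{*c}$ has the form $DU+\overline{D'U}$, where $D'$ has no constant term. If it kills $V_0$, then $D\phi+\overline{D'\phi}=0$. By isotropy these two terms are Hermitian-orthogonal, so both vanish. Hence $Y+\bar Y=(V/V_0)^{*c}$. It follows that the class of $\si$ is determined by the Hermitian form $\si(y,\bar y')$ on $Y/(Y\cap\bar Y)$. This space has dimension $r-\frac12\dim(Y\cap\bar Y)\le r$, which gives the bound.
\end{proof}

\subsection{Tangential fields}

We need to know that the fields in $T$ carry no obstruction on their own. For $m=2$ and low degree, see \cite{LeWo,BoFe}. Step (a) below is the lifting theorem of \cite{LeWo,Ka}, of which we include a short proof.

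\begin{prop}\label{prop:T}
The reduced energy vanishes on $T$.
\end{prop}

\begin{proof}
We may take $k=0$. We use the following facts from \cite{Ca,Ba}. Let $Z$ be the manifold of isotropic $m$-planes in $\CC^{2m+1}$. The $m$-vector $\omega=\pb\phi\wedge\dots\wedge\pb^m\phi$ is not identically zero. It defines a holomorphic map $P:S^2\to Z$, with $P^\perp=P\oplus\CC\phi$ for the bilinear product. This map is \emph{horizontal}: the holomorphic $\wedge^2P^*$-valued form $\Theta(P)(p,p')=\inn{\pa p,p'}\dd z$ is zero. Conversely, for any horizontal holomorphic $P$, the unit normal to $P\oplus\bar P$ is harmonic.

As $Z$ is homogeneous, the holomorphic maps near $P$ form a manifold with tangent space $H^0(P^{-1}T'Z)$. By fullness, the bundle $P$ contains no non-zero constant vector, so it is a sum of negative line bundles. Hence $H^0(\wedge^2P)=0$. By Serre duality, the spaces in which $\Theta$ takes its values therefore form a vector bundle over that manifold. It suffices to prove (a) and (b) below: the implicit function theorem then shows that every Jacobi field is integrable.

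\smallskip
(a) \emph{Every $v\in T$ is induced by an element of $\ker\dd\Theta_P$.} By Lemma \ref{lem:iso} with $\si=0$ and $\psi=v$, the map $u=\phi+\ep v$ is isotropic modulo $\ep^2$. Where $\omega\ne0$, let $P_\ep$ be the span of $\pb u,\dots,\pb^mu$. It is the orthogonal complement of the span of $P_\ep$ and $u$, so it contains $\pb^{m+1}u$. It is thus holomorphic. It is horizontal because $\pa\pb^ju$ is a combination of $u,\dots,\pb^{j-1}u$. Its derivative $\dot P$ sends $\pb^j\phi$ to $\pb^jv$ modulo $P$, and induces $v$.

The same formula for $\pa\pb^j\phi$ shows that $\omega$ is an antiholomorphic section of $\wedge^mP$ for the induced connection. So, near a zero, $\omega$ is $\bar z^a$ times a nowhere zero section, and $\bar z^a\dot P$ is smooth by Cramer's rule. Applying $\pb^a$ shows that $\dot P$ extends over the zero.

\smallskip
(b) \emph{$\dd\Theta_P$ is surjective.} Identify $\mathfrak{so}(2m+1,\CC)$ with $\wedge^2\CC^{2m+1}$, and let $\mathfrak q$ be the bundle of stabilizers of $P$. Its orthogonal complement is $P\wedge P^\perp$, whose elements kill $P$. The subbundle $\wedge^2P$ consists of the elements which kill $P^\perp$. Any smooth $\chi:S^2\to\mathfrak{so}(2m+1,\CC)$ with $\pb\chi\in\mathfrak q$ defines a tangent vector at $P$, and $\dd\Theta_P(\chi)(p,p')=\inn{(\pa\chi)p,p'}\dd z$.

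By Serre duality, a linear form which vanishes on the image is given by a class in $H^1(\wedge^2P)$. Since every $(0,1)$-form on $S^2$ is $\pb$-exact, this class is represented by $\pb\xi\,\dd\bar z$, where $\xi:S^2\to\mathfrak{so}(2m+1,\CC)$ and $\pb\xi\in\wedge^2P$. For all $\chi$ as above, Stokes' theorem gives
$$
0=\int\tr(\pa\chi\,\pb\xi)\,\dd z\wedge\dd\bar z=\int\tr(\pb\chi\,\pa\xi)\,\dd z\wedge\dd\bar z.
$$
Here $\pb\chi\,\dd\bar z$ is an arbitrary $\mathfrak q$-valued $(0,1)$-form, so $\pa\xi\in P\wedge P^\perp$. Hence $\pa\pb(\xi\phi)=\pa(\xi\pb\phi)=\xi\,\pa\pb\phi$, and the components of $\xi\phi$ lie in $V^c$.

As $\inn{\xi\phi,\phi}=0$, Lemma \ref{lem:prod}(i) shows that $\sum_i(\xi\phi)_i\cdot\phi_i=0$ in $\Sym^2V^c$. The $\phi_i$ are linearly independent, so $\xi\phi=\xi_0\phi$ for a constant skew matrix $\xi_0$. Subtract $\xi_0$ from $\xi$. Differentiating $\xi\phi=0$ repeatedly then gives $\xi\,\pb^j\phi=0$ for all $j$. So $\xi$ is a section of $\wedge^2P$, and the class is zero.
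\end{proof}

\subsection{The cubic normal form}

\begin{thm}\label{th:cubic}
Let $\phi:S^2\to S^n$ be a non-constant harmonic map which is full in a subsphere of codimension $k$, and let $2r=\dim V/V_0$. Then there are real-analytic coordinates $(y,S,B)$ centred at $0\in K$, where $y$ is a real vector, $S$ a complex symmetric $r\times r$ matrix and $B$ a complex $r\times k$ matrix, in which
$$
f=\Re\tr(B^TSB).
$$
\end{thm}

\begin{proof}
By Proposition \ref{prop:T} we may assume that $k\ge1$. Apply Theorem \ref{th:hol} with $\Ga=\mathrm O(k)$. The fixed space of $\Ga$ is $T$, so $W$ vanishes on $T_*$. By invariance, the cubic term of $W$ has the form
$$
W_3(x,u_1,\dots,u_k)=\sum_ab_x(u_a,u_a)\qquad(x\in T_*,\ u_a\in V_*).
$$
Here $b_x$ is a complex symmetric form on $V_*$, complex-linear in $x$. Since $\dd h_0=\mathrm{Id}$, \eqref{f3} gives $\Re b_x=-q_x$.

Let $V_1$ be the complex span of $V_0\cap V_*$. Each $b_x$ descends to $V_*/V_1$, which has complex dimension $r'\le r$. The complex symmetric forms on this space have real dimension $r'(r'+1)$. By Lemma \ref{lem:prod}(ii) we must have $r'=r$, so $V_1=V_0\cap V_*$, and \emph{$x\mapsto b_x$ maps $T_*$ onto the space of these forms}. Choose a complex complement $V'\cong\CC^r$ of $V_1$ in $V_*$, so that $V=V_0\oplus V'$.

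By \S\ref{sub:red}, rotations of $S^n$ give analytic vector fields which annihilate $f\circ h$ and whose values at $0$ form a basis of $V_0\otimes\RR^k$. Follow their flows in succession, starting from $T\oplus(V'\otimes\RR^k)$. This gives coordinates in which $f\circ h$ is independent of the flow times. It thus suffices to consider $W(x,B)$ for $x\in T_*$ and $B\in V'\otimes\RR^k=\CC^{r\times k}$.

This function is $\mathrm O(k)$-invariant and vanishes for $B=0$. By the first fundamental theorem for the orthogonal group, each of its homogeneous terms lies in the ideal generated by the entries of $BB^T$. By Krull's theorem so does $W$. Thus
$$
W(x,B)=\tr\bigl(S(x,B)\,BB^T\bigr)
$$
with $S$ holomorphic and symmetric. The terms of degree two in $B$ give $S(x,0)=b_x+O(|x|^2)$. Since $x\mapsto b_x$ is surjective, $S$ and $B$ form part of a coordinate system.
\end{proof}

The critical set of the cubic is the cone $SB=0$, $BB^T=0$. So a Jacobi field is integrable exactly when its components satisfy these equations, and there is a non-integrable one exactly when $kr\ne0$.

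\begin{exm}\label{ex:LW}
The rational map $(z^3+1)/z$ has $m=1$ and $r=1$ \cite[\S3]{LeWo}. As a map to $S^3$ it has $f=\Re(sb^2)$. The critical set is the manifold $b=0$, and no field with $b\ne0$ is integrable. As a map to $S^4$ it has $f=\Re(s\,b_+b_-)$, where $b_\pm=b_1\pm ib_2$, and the critical set has three branches. These are the two phenomena found in \cite{LeWo}.
\end{exm}

\begin{cor}\label{cor:Loj}
Let $\phi:S^2\to S^n$ be harmonic. Then there is a constant $C$ such that, for all $u$ which are $C^{2,\al}$-close to $\phi$,
$$
|E(u)-E(\phi)|\le C\|\tau(u)\|^{3/2}.
$$
If $\phi$ has a non-integrable Jacobi field, no larger exponent is possible.
\end{cor}

\begin{proof}
By \eqref{est}, it suffices to show that $|f|\le C|\nabla f|^{3/2}$. This is independent of coordinates, and trivial for constant $\phi$. For the cubic, $|\nabla f|$ is comparable to $|SB|+|Q|$, where $Q=BB^T$.

After a unitary change of basis of $\CC^r$, the rows of $B$ are Hermitian-orthogonal, with lengths $\beta_j$, say. Then $|SB|^2=\sum|S_{ij}|^2\beta_j^2$. Since $S$ is symmetric, $|S_{ij}|\max(\beta_i,\beta_j)\le|SB|$. Also $|Q_{ij}|\le\beta_i\beta_j$, so that $|Q_{ij}|\le|Q|^{1/2}\max(\beta_i,\beta_j)$. Hence
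$$
|f|\le\sum|S_{ij}Q_{ij}|\le r^2|SB|\,|Q|^{1/2}\le C|\nabla f|^{3/2}.
$$

If $kr\ne0$, choose $v$ with $f_3(v)\ne0$ and put $u=\exp_\phi\Psi(\ep v)$. Then $E(u)-E(\phi)\sim\ep^3f_3(v)$, whereas $\|\tau(u)\|=O(\ep^2)$ by \eqref{grad}.
\end{proof}

\section{Rates of convergence}\label{sec:rates}

For $\delta\in\{0,1\}$ and $u:[t_0,\infty)\times S^2\to N$, consider the equation
\begin{equation}\label{evol}
\delta\,\nabla_t\dot u-\dot u+\tau(u)=0.
\end{equation}
For $\delta=0$ this is the heat flow. For $\delta=1$ it says that $x\mapsto u(-\ln|x|,x/|x|)$ is harmonic on a punctured ball in $\RR^3$. Say that $u$ \emph{tends to} $\phi$ if $u(t+\cdot,\cdot)\to\phi$ smoothly on $[0,1]\times S^2$ as $t\to\infty$; we then write $u(t)=\exp_\phi w(t)$. When $\delta=1$, this means that $\phi$ is the tangent map at the origin.

If all Jacobi fields are integrable, every such $w$ decays exponentially in $t$, see \cite{AdSi} and \cite[\S2]{ChHu}. For the converse, the construction of D.~Adams and L.~Simon \cite{AdSi} needs a sign condition on $f$. Theorem \ref{th:hol} shows that, in our setting, this condition always holds.

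\begin{thm}\label{th:slow}
Let $\phi:S^2\to N$ be a harmonic map to a compact symmetric space which has a non-integrable Jacobi field, and let $p$ be the order of vanishing of $f$. Then, for each $\delta\in\{0,1\}$, there is a solution of \eqref{evol} tending to $\phi$ such that $t^{1/(p-2)}w(t)$ converges to a non-zero Jacobi field.

The same holds with $p$ the order of $f|_{K^\Ga}$, for any group $\Ga$ as in Theorem \ref{th:hol} with $f|_{K^\Ga}\not\equiv0$.
\end{thm}

\begin{proof}
For the second statement, work throughout with $\Ga$-invariant fields. By Theorem \ref{th:hol}, the leading term $f_p$ is the real part of a non-zero homogeneous holomorphic polynomial. So its maximum on the unit sphere is positive. A suitable positive multiple $v_0$ of a maximum point then satisfies $\nabla f_p(v_0)=v_0/(p-2)$. This is the Adams--Simon condition. We deduce the result for both values of $\delta$ at once by using a centre manifold.

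In terms of $w$, equation \eqref{evol} is semilinear, and has the form
\begin{equation}\label{evol-w}
\delta\bigl(\ddot w+O(|\dot w|^2)\bigr)-\dot w=\bigl(1+O(|w|)\bigr)\Mm(w).
\end{equation}
Regard it as a first-order equation in $W^{4,2}$ if $\delta=0$, and in $W^{4,2}\times W^{3,2}$ if $\delta=1$. The exponents $\mu$ of its linearization are those for which $\delta\mu^2-\mu$ is an eigenvalue of $J$. The only one on the imaginary axis is $0$, which is semisimple with eigenspace $K$. Expansion in eigenfields of $J$ gives an exponential dichotomy on the complement.

The centre manifold theorem \cite{VaIo} therefore applies. It gives a map $\Lambda(v)=v+O(|v|^2)$ with $\Pi\Lambda(v)=v$, and a vector field $X(v)=O(|v|^2)$ on $K$, both of any prescribed finite smoothness, with the following property: $w=\Lambda(v)$ solves \eqref{evol-w} whenever $v$ is a small solution of $\dot v=X(v)$.

For such solutions, $\dot w=X+O(|v||X|)$ and $\ddot w=O(|v||X|)$. So $\Mm(w)=-X+O(|v||X|)$, and \eqref{est} gives $\nabla f=-X+O(|v||X|)$. Hence $X=-\nabla f_p+O(|v|^p)$.

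Put $\varrho=t^{-1/(p-2)}$ and $v=\varrho\,\theta$, and use $\ln t$ as time. The equation $\dot v=X(v)$ becomes
$$
\varrho'=-\frac{\varrho}{p-2},\qquad\theta'=\frac{\theta}{p-2}+\varrho^{1-p}X(\varrho\,\theta).
$$
This system extends as a $C^2$ system across $\varrho=0$, with an equilibrium at $(0,v_0)$. The linear form $\varrho$ is an eigencovector of the linearization there with negative eigenvalue, so it does not vanish on the stable subspace. The stable manifold thus contains a trajectory with $\varrho>0$. This gives the required solution, which converges smoothly by interior estimates.
\end{proof}

For spheres, only one slow rate is possible.

\begin{thm}\label{th:rate}
Let $u$ be a solution of \eqref{evol} with values in $S^n$ which tends to a harmonic map $\phi$. Then either $w(t)$ decays exponentially, or $t\,w(t)$ converges to a non-zero Jacobi field. Solutions of the second kind exist if and only if $\phi$ is non-full and has an extra eigenfunction. In particular, they exist for every $n\ge3$.
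\end{thm}

\begin{proof}
By \eqref{evol},
$$
H(t):=E(u(t))-E(\phi)-\tfrac\delta2\|\dot u(t)\|^2=\int_t^\infty\|\dot u\|^2.
$$
The function $\dot u$ satisfies a linear parabolic or elliptic system whose coefficients are bounded together with their derivatives. Interior estimates and \eqref{evol} give $\|\tau(u(t))\|^2\le C\int_{t-1}^{t+1}\|\dot u\|^2$. So, by Corollary \ref{cor:Loj}, the numbers $a_j=H(2j)$ satisfy
$$
a_{j+1}^{4/3}\le C(a_j-a_{j+1})
$$
for large $j$. We may assume that they are positive. Treating the cases $a_{j+1}\le a_j/2$ and $a_{j+1}>a_j/2$ separately, we obtain $a_{j+1}^{-1/3}-a_j^{-1/3}\ge c>0$. Thus $H(t)=O(t^{-3})$, and
$$
\int_t^{2t}\|\dot u\|\le\bigl(tH(t)\bigr)^{1/2}=O(1/t).
$$
Summing over dyadic intervals gives $\|w(t)\|=O(1/t)$.

B.~Choi and P.-K.~Hung \cite[\S2]{ChHu} prove the following for a class of equations which includes \eqref{evol-w}: if $w$ tends to zero but not exponentially, then $t^{1/(l-2)}w(t)$ converges to a non-zero element of $K$ for some rational $l\ge3$. Our bound forces $l=3$.

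If $kr=0$, then $f\equiv0$ and the decay is exponential. If $kr\ne0$, then $p=3$ by Theorem \ref{th:cubic}, and Theorem \ref{th:slow} applies. Example \ref{ex:LW} gives such a map for every $n\ge3$.
\end{proof}

\section{Examples in Grassmannians}\label{sec:Gr}

We finally show that Corollary \ref{cor:Loj} and Theorem \ref{th:rate} have no analogue which is valid for all symmetric spaces.

\begin{thm}\label{th:Gr}
For each $q\ge3$, there are a harmonic map $\phi:S^2\to G_{q+2}(\CC^{2q+4})$ and an integer $p\ge q+1$ with the following properties.

{\rm(i)} For each $\delta\in\{0,1\}$, there is a solution of \eqref{evol} tending to $\phi$ for which $t^{1/(p-2)}w(t)$ has a non-zero limit.

{\rm(ii)} No inequality $|E(u)-E(\phi)|\le C\|\tau(u)\|^\gamma$ with $\gamma>1+1/q$ holds near $\phi$.
\end{thm}

\subsection{The maps}

Write $\CC^{2q+4}=X\oplus X_0$, where $X$ and $X_0$ have orthonormal bases $e_0,\dots,e_{2q}$ and $e'_0,e'_1,e'_2$. Let $D$ be the diagonal operator with $De_i=2i\,e_i$ \ $(0\le i\le 2q)$ and with eigenvalues $-1$, $4q-1$, $4q+1$ on $e'_0,e'_1,e'_2$. Put $a'=e'_0+e'_1+e'_2$ and $A_0=\CC a'$. For $\ep\in\CC$, let $A\subset X$ be spanned by
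\begin{gather*}
a_1=e_0+e_1+e_3,\qquad a_q=e_{2q-2}+\ep\,e_{2q-1}+e_{2q},\\
a_j=e_{2j-2}+\ep\,e_{2j-1}+e_{2j+1}\quad(1<j<q).
\end{gather*}
The curves $A(z)=z^DA$ and $A_0(z)=z^DA_0$ are holomorphic on $S^2$. The first depends smoothly on $\ep$, since the first terms of the $a_j$ are linearly independent, as are their last terms. So
$$
\phi^\ep(z)=A(z)\oplus\bigl(X_0\cap A_0(z)^\perp\bigr)
$$
is a smooth family of harmonic maps; here $\perp$ refers to the Hermitian product. These maps are fixed by the circle $\Ga$ which rotates $z$ through $\theta$ and acts by $e^{i\theta D}$ on the codomain. We take $z_0=0$ and $\phi=\phi^0$.

For $\ep=0$, let $X_j$ be the span of the basis vectors occurring in $a_j$. Then $X=X_1\oplus\dots\oplus X_q$. The map $\phi$ is also fixed by the torus $\mathbb T$ which acts by scalars on each of $X_0,\dots,X_q$.

Embed the Grassmannian in $\mathrm U(2q+4)$ by sending a subspace to the reflection in it. A vector field $v$ along $\phi^\ep$ is then given by a skew-Hermitian matrix $(\phi^\ep)^{-1}v$ which anticommutes with $\phi^\ep$. Call the field \emph{mixed} if this matrix interchanges $X$ and $X_0$. By symmetry, the mixed part of a Jacobi field is a Jacobi field.

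\subsection{Their invariant Jacobi fields}

\begin{lem}\label{lem:mixed}
The space of $\Ga$-invariant mixed Jacobi fields along $\phi^\ep$ is isomorphic, as a real vector space, to $(\operatorname{coker}\mu)^*\oplus\ker\mu$, where
$$
\mu:A\oplus\CC\to X/A,\qquad\mu(a,c)=Da+c\,e_{2q}\bmod A.
$$
It is zero for $\ep\ne0$. For $\ep=0$ it is the sum of two real planes, one linking $X_0$ with $X_1$ and the other linking $X_0$ with $X_q$.
\end{lem}

\begin{proof}
We first write the Jacobi equation as the closedness of a $1$-form, as in \cite{CHX}. Split the trivial bundle with fibre $M=\Hom(X,X_0)$ orthogonally as $M_1\oplus M_0\oplus M_{-1}$, where
$$
M_1=\Hom(A(z)^\perp,A_0(z)),\qquad M_{-1}=\Hom(A(z),A_0(z)^\perp).
$$
Subscripts will denote components. By holomorphicity, $\pb M_j\subset M_j\oplus M_{j+1}$ and $\pa M_j\subset M_j\oplus M_{j-1}$. A mixed field is given by a section $\xi$ of $M_0$. Linearizing the equation $\dd{*}(u^{-1}\dd u)=0$ gives
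$$
\dd{*}\bigl((\dd\xi)_0-(\dd\xi)_1-(\dd\xi)_{-1}\bigr)=0.
$$
Equivalently, $\kappa(\xi)=(\pa\xi)_0+(\pb\xi)_1$ is closed.

Let $\Tt$ be the space of invariant maps $\si:S^2\to M$ with $\pb\si\in M_1$ and $\pa\si\in M_0\oplus M_1$, modulo sections of $M_1$. Define $\tilde\Tt$ by interchanging $\pa$ with $\pb$ and $M_1$ with $M_{-1}$. There are no non-zero invariant constants in $M$. So an invariant Jacobi field $\xi$ has $\kappa(\xi)=\dd\si$ for a unique invariant $\si$, and it gives an element $([\si],[\xi-\si])$ of $\Tt\oplus\tilde\Tt$. Conversely, if $[\si]\in\Tt$, then $\kappa(\si_0)=\dd(\si-\si_1)$; so $\si_0$ is a Jacobi field, which gives $([\si],0)$. The same holds for $\tilde\Tt$. Thus $([\si],[\tilde\si])\mapsto\si_0+\tilde\si_0$ is an isomorphism onto the invariant mixed Jacobi fields. Taking adjoints identifies $\tilde\Tt$ with the space $\Tt$ formed from $\Hom(X_0,X)$.

An element of $\Tt$ is an invariant holomorphic section $z^D\si z^{-D}$ of $M/M_1$, with $\si\in M$. From now on, take all fibres at $z=1$. Let $M=M^>\oplus M^<$ be the splitting by the sign of $\operatorname{ad}D$. Lifting to $M$ near $0$ and averaging over $\Ga$, we see that the section is regular at $0$ if and only if $\si\in M^>+M_1$. Similarly, it is regular at $\infty$ if and only if $\si\in M^<+M_1$. So $\si$ can be taken to be the $M^>$-component $\gamma^>$ of some $\gamma\in M_1$, and
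$$
\Tt\cong\{\gamma\in M_1:[D,\gamma^>]A\subset A_0\}\big/\{\gamma\in M_1:\gamma^>\in M_1\}.
$$

Here $\gamma=a'\otimes\beta$, where $\beta\in X^*$ kills $A$. If $a\in A$ has last coordinate $c$, the components of $[D,\gamma^>]a$ are
$$
0,\qquad c\,\beta(e_{2q})-\beta(Da),\qquad-\beta(Da).
$$
These are equal for all $a$ exactly when $\beta$ kills the image of $\mu$. The first and last rows of $\gamma^>$ are $0$ and $\beta$, so $\gamma^>\in M_1$ only if $\beta=0$. Hence $\Tt\cong(\operatorname{coker}\mu)^*$.

For $\Hom(X_0,X)$, we have $\gamma:X_0\to A$ with $\gamma a'=0$. Let $a=\gamma e'_0$, and let $c$ be the last coordinate of $\gamma e'_1$. Then $\gamma^>$ sends $e'_0,e'_1,e'_2$ to $a$, $c\,e_{2q}$, $0$. The condition $[D,\gamma^>]a'\in A$ reads $\mu(a,c)=0$. Since $e_{2q}\notin A$, the class of $\gamma$ is zero exactly when $(a,c)=0$. Hence $\tilde\Tt\cong\ker\mu$.

The domain and codomain of $\mu$ both have dimension $q+1$. Let $\ep\ne0$, and let $\beta$ kill $A$, $DA$ and $e_{2q}$. If $\beta$ kills the last term of $a_j$, then $\beta(a_j)=\beta(Da_j)=0$ shows that it kills all three terms. Descending from $j=q$, we get $\beta=0$, so $\mu$ is bijective.

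For $\ep=0$, the space $A+DA$ is the sum of $X_2,\dots,X_q$ and a plane in $X_1$. So the cokernel of $\mu$ is a line coming from $X_1$, and its kernel is a line coming from $X_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Gr}]
First, \emph{$f|_{K^\Ga}$ is not identically zero}. Otherwise the invariant harmonic maps near $\phi$ would form a manifold with tangent space $K^\Ga$ at $\phi$. By Lemma \ref{lem:mixed}, its tangent vectors at $\phi^\ep$ have no mixed part for small $\ep\ne0$. By continuity the same would hold at $\phi$, contradicting that lemma. Let $p$ be the order of $f|_{K^\Ga}$.

Next, the fixed space of the circle in $\mathbb T$ which acts on $X_0$ consists of the Jacobi fields tangent to $G_q(X)\times G_2(X_0)$. Our map to this product is holomorphic once the complex structure of the second factor is reversed. So these Jacobi fields are holomorphic (see \cite[\S1.5]{LeWo}), and they are integrable because the product is a homogeneous complex manifold. Hence \emph{$f$ vanishes on the fields with no mixed part}.

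If $i,j\ge1$ and $|i-j|\ge2$, all eigenvalues of $\operatorname{ad}D$ on $\Hom(X_i,X_j)$ have the same sign. By the regularity criterion used in the lemma, no non-zero invariant holomorphic field links $X_i$ with $X_j$.

Now apply Theorem \ref{th:hol} with the group $\Ga\times\mathbb T$. The eigenvalues of $D$ are distinct, so $\fp^\Ga=0$, and $K^\Ga$ is a complex subspace of $K_*$. Choose linear complex coordinates on it which are weight vectors for $\mathbb T$. Each has weight $0$ or $\chi_i-\chi_j$, where $\chi_i$ is the weight of $X_i$. In the latter case we have shown that $\{i,j\}$ is an edge of the cycle $0,1,\dots,q,0$. Each of the edges $\{0,1\}$ and $\{0,q\}$ carries exactly one coordinate.

Since $f$ vanishes on the fields with no mixed part, every monomial of $W|_{K^\Ga}$ contains one of these two coordinates. The monomial has total weight zero, so the signed number of its factors on an edge is the same for all edges of the oriented cycle. This number is non-zero on an edge at $0$. The monomial therefore has a factor on each of the $q+1$ edges, and $p\ge q+1$.

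Part (i) now follows from Theorem \ref{th:slow}. For (ii), choose $v\in K^\Ga$ at which the leading term of $f|_{K^\Ga}$ is non-zero. Along $u=\exp_\phi\Psi(av)$, the difference $E(u)-E(\phi)$ has exact order $a^p$ as $a\to0$, whereas $\|\tau(u)\|=O(a^{p-1})$. So the inequality requires $\gamma\le p/(p-1)\le1+1/q$.
\end{proof}

\end{document}
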